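\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newenvironment{Dem}[1][]{\par\smallskip\noindent\textsf{\textbf{Proof#1 --}}\ }{\hfill$\rhd$\par\medskip}
\numberwithin{equation}{section}

\title{Exit times, metastability and fractional Brownian rough paths}
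\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Freidlin--Wentzell theory of small random perturbations to rough differential equations driven by a fractional Brownian motion of any Hurst index $H\in(1/4,1)$. We prove the Arrhenius law for the exit time from a domain and locate the exit point. On a compact manifold, we obtain a large deviation principle for the stationary laws, and its analogue on every exponential time scale. The rough cocycle of Bailleul, Riedel and Scheutzow takes the place of the Markov property.
\end{abstract}

\maketitle

\section*{Introduction}

The theory of Freidlin and Wentzell \cite{FW12} describes the solution of
\begin{equation}\label{eq:sde}
dX_t=b(X_t)\,dt+\eps\sum_{i=1}^d\sigma_i(X_t)\circ dB^i_t,\qquad X_0=x,
\end{equation}
for a Brownian motion $B$ and small $\eps$, over times of order $e^{\lambda/\eps^2}$. The solution leaves a neighbourhood of an attractor of $b$ after a time $\exp\big((\bar U+o(1))/\eps^2\big)$, where $\bar U$ is the least action needed to reach the boundary. This is the \emph{Arrhenius}, or \emph{Kramers}, \emph{law}. If there are several attractors, the stationary law satisfies a large deviation principle whose rate function is a minimum over spanning trees, and each time scale has its own \emph{metastable state}. The proofs cut a trajectory into excursions, estimate each of them by Schilder's theorem, and glue the estimates together with the strong Markov property. They also use that the action of a concatenation is the sum of the actions.

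\smallskip

Suppose now that $B$ is a fractional Brownian motion with Hurst index $H\in(1/4,1)$, and read \eqref{eq:sde} as a rough differential equation. Schilder's theorem still holds \cite{LQZ02,MS06,FV10}, so bounded time intervals are well understood. The gluing step breaks down for every $H\neq1/2$. The solution is not Markov, and the action is a nonlocal quadratic form, so that the cost of an excursion depends on what the noise does before and after it. The problem is to decide whether the Freidlin--Wentzell picture survives, and with which costs.

\smallskip

We solve it with an idea of Bailleul, Riedel and Scheutzow \cite{BRS17}. They realise the lift of $B$ as a cocycle on the space $\Omega$ of rough paths indexed by the real line, and deduce that a rough differential equation generates a random dynamical system, with no exceptional set. For our purpose this has a useful consequence. The pair (position, noise) moves under one continuous flow $\Theta$, which does not depend on $\eps$. Only the measure on $\Omega$ does. Orbits of finite action, which form a null set, are orbits of the same flow. Restarting at a stopping time can then be replaced by compactness arguments for $\Theta$, together with Cameron--Martin translations that act on the future only.

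\medskip

We obtain two results. Write $I(h)$ for the action of a control $h$ defined on the \emph{whole} real line. Theorem \ref{thm:exit} concerns the exit time $\tau$ from a domain $D$ containing one attractor, which may be an equilibrium, a limit cycle or a transitive chaotic set. It states that
\[
\eps^2\log\tau\to\bar U\quad\text{in probability},\qquad \eps^2\log\E[\tau]\to\bar U,
\]
where $\bar U$ is the least action of a controlled orbit that leaves the attractor at time $-\infty$ and reaches $\partial D$. The exit takes place near the minimisers. Theorem \ref{thm:meta} treats systems with several attractors on a compact manifold. The stationary laws satisfy a large deviation principle with rate function
\[
R(y)=\min_i\big(w_i+U_i(y)\big).
\]
Here $U_i(y)$ is the cost of \emph{passing through} $y$ when coming from the $i$-th recurrent class. The weights $w_i$ are given by the tree formula, applied to the costs $V_{ij}$ of \emph{settling} in class $j$ when coming from class $i$. For Brownian motion one can switch the control off on arrival, and a single quasipotential suffices. With memory, switching off changes the action, and we need both families of costs. The same theorem gives the large deviations at an independent exponential time of mean $e^{\lambda/\eps^2}$, and hence the metastable states. All results are on the logarithmic scale. We do not study prefactors or the limit law of $\tau/\E[\tau]$.

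\medskip

Earlier work on these questions is of three kinds. At fixed $\eps$, stationary solutions and convergence towards them were studied in \cite{Hai05,HP13,DPT19}, and synchronization in \cite{BG26}. For small additive noise, the concentration estimates of \cite{EKN20,BB25} bound the probability of leaving a small neighbourhood of a stable equilibrium branch. Linear equations fall under the theory of Gaussian extremes \cite{Pic69}, and perturbations by function-valued Gaussian processes are discussed in \cite[Section 4.5]{FW12}. Finally, escape rates and stationary tails under noise with long memory have been computed in physics by numerical or heuristic methods \cite{SGC10,BBVG24,MS24}. We know of no earlier proof of the Arrhenius law or of the tree formula for nonlinear equations with $H\neq1/2$, even for additive noise.

Two of our tools are borrowed. Extracting a subsequential rate function for invariant measures, and identifying it through balance equations, is the method of Puhalskii \cite{Puh03,Puh20}, developed for actions that are additive in time. Lemma \ref{lem:cross} combines Conley's chain recurrence \cite{Con78} with a profile decomposition in the style of \cite{Ger98}.

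\medskip

Section \ref{sec:flow} introduces the flow $\Theta$ and studies its orbits of finite action. Section \ref{sec:exit} solves the exit problem. Section \ref{sec:meta} deals with stationary laws and metastability. The Gaussian facts that we quote are gathered in an appendix.

\subsection*{Notation and conventions}\leavevmode

\smallskip

\noindent$\bullet$ Throughout, $M$ is a compact connected Riemannian manifold and $b,\sigma_1,\dots,\sigma_d$ are smooth vector fields on it. A bounded domain of $\R^m$ is viewed as a subset of a large torus. We call $\sigma$ \emph{elliptic} at $y$ if the $\sigma_i(y)$ span $T_yM$. The flow of $b$ is denoted by $\phi$.

A \emph{$\delta$-chain} from $y$ to $y'$ is a sequence $y=y_0,\dots,y_n=y'$, with $n\geq1$, such that $\dist(\phi_{t_k}y_k,y_{k+1})<\delta$ for some $t_k\in[1,2]$. The \emph{chain recurrent set} $\cR$ consists of the points joined to themselves by a $\delta$-chain for every $\delta>0$. A \emph{forward limit set} is the set of accumulation points of one orbit of $\phi$ as $t\to+\infty$. It is compact and invariant, and any two of its points are joined by a $\delta$-chain for every $\delta$.

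\smallskip

\noindent$\bullet$ Numbers $a_\eps\geq0$ have \emph{rate at least} $c$ if $\liminf_{\eps\to0}(-\eps^2\log a_\eps)\geq c$, and \emph{rate at most} $c$ if the upper limit is at most $c$. Finite measures satisfy the large deviation principle (LDP) with good rate function $J$ if the sets $\{J\leq c\}$ are compact, the measure of each closed set $F$ has rate at least $\inf_FJ$, and that of each open set $O$ has rate at most $\inf_OJ$.

\smallskip

\noindent$\bullet$ We fix $H\in(1/4,1)$ and a two-sided $d$-dimensional fractional Brownian motion $B$ with independent components. Its Cameron--Martin space $\cH$ consists of the continuous paths $h\colon\R\to\R^d$ with $h_0=0$ whose derivative lies in the homogeneous Sobolev space of order $H-1/2$. The norm and the \emph{action} are
\[
\|h\|^2=\frac{1}{2\pi\,\Gamma(2H+1)\sin(\pi H)}\int_\R|\xi|^{2H-1}\Big|\int_\R e^{-i\xi t}\,dh_t\Big|^2d\xi,\qquad I(h)=\tfrac12\|h\|^2 .
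\]
The shifts $\theta_th=h_{t+\cdot}-h_t$ are unitary, and $\theta_th\to0$ weakly as $|t|\to\infty$ by the Riemann--Lebesgue lemma. We write $\cD_+$ for the set of $k\in\cH$ with $\dot k\in C_c^\infty((0,\infty),\R^d)$, and $\cH_+$ for its closure.

\section{The rough cocycle and its orbits of finite action}\label{sec:flow}

Fix $p$ with $\max(2,1/H)<p<4$. Let $\Omega$ be the space of geometric $p$-rough paths over $\R^d$ indexed by $\R$, with the topology of $p$-variation convergence on compact intervals. We write $0$ for the trivial rough path, and define shifts on increments by $(\theta_u\omega)_{s,t}=\omega_{s+u,t+u}$. Let $\P_\eps$ be the law of the Friz--Victoir lift of $\eps B$. For $t\in\R$, let $\varphi_t(\omega)y$ be the value at time $t$ of the solution of
\[
dy_t=b(y_t)\,dt+\sigma(y_t)\,d\omega_t,\qquad y_0=y .
\]
To solve this equation, embed $M$ in a Euclidean space and extend the vector fields with compact support. Under $\P_\eps$, the process $X_t=\varphi_t(\omega)x$ is the solution of \eqref{eq:sde}.

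By \cite[Sections 1--3]{BRS17}, the space $\Omega$ is Polish, the shifts preserve $\P_\eps$, and
\[
\varphi_{t+s}(\omega)=\varphi_t(\theta_s\omega)\circ\varphi_s(\omega)\qquad\text{for every }\omega\in\Omega .
\]
The identity extends to negative times because the maps are invertible. The map $\varphi_t(\omega)$ depends only on the increments of $\omega$ between $0$ and $t$. The shift is jointly continuous by the estimates in \cite[Section 2.1]{BRS17}, and so is $\varphi$ by Lyons' continuity theorem. Hence
\[
\Theta_t(y,\omega)=\big(\varphi_t(\omega)y,\,\theta_t\omega\big)
\]
is a continuous flow on $Z=M\times\Omega$. We give $Z$ the sum of the metrics of its factors.

We identify $h\in\cH$ with its Young lift in $\Omega$, and set $I=\infty$ on $\Omega\setminus\cH$. For $k\in\cH$, let $\ell_k$ be the associated Paley--Wiener functional of the first level of $\omega$. Under $\P_\eps$ it is centred Gaussian with variance $\eps^2\|k\|^2$. The following facts are standard, and references are given in the appendix.

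\begin{prop}\label{prop:gauss}\leavevmode
\begin{itemize}
\item[(i)] The measures $\P_\eps$ satisfy the LDP on $\Omega$ with good rate function $I$. On each ball of $\cH$, the topology of $\Omega$ is the weak topology of $\cH$.
\item[(ii)] For $h\in\cH$ and $T>0$, let $h^T$ be the path that equals $h$ on $[-T,\infty)$ and is constant on $(-\infty,-T]$. Then $\theta_{-T}h^T\in\cH_+$, and $\|h^T-h\|\to0$ as $T\to\infty$.
\item[(iii)] If $\dot k$ is smooth and compactly supported, the translation $\sT_k$ by $k$ is a homeomorphism of $\Omega$, with $\sT_kh=h+k$ on $\cH$. For Borel sets $A\subset\Omega$,
\begin{equation}\label{eq:CM}
\P_\eps(\sT_kA)=\int_A\exp\Big(-\frac{\ell_k+I(k)}{\eps^2}\Big)\,d\P_\eps .
\end{equation}
\end{itemize}
\end{prop}

By continuity of $\varphi$, for each $\delta>0$ there is a neighbourhood $\cN_\delta$ of $0$ in $\Omega$ on which $\dist(\varphi_t(\omega)y,\phi_ty)<\delta$ for all $y\in M$ and $t\in[0,2]$. Cutting time into intervals with lengths in $[1,2]$, we get the following rule.
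\begin{equation}\label{eq:chain}
\text{If $u\geq1$ and $\theta_t\omega\in\cN_\delta$ for $0\leq t\leq u$, a $\delta$-chain joins $y$ to $\varphi_u(\omega)y$.}
\end{equation}
The next lemma is the usual property of asymptotic pseudotrajectories \cite{BH96}.

\begin{lem}\label{lem:limit}
Let $z\in M\times\cH$. In each time direction, the accumulation points of $\Theta_tz$ form a set $\Lambda\times\{0\}$, where $\Lambda$ is a nonempty, compact, connected and $\phi$-invariant subset of $\cR$.
\end{lem}

\begin{Dem}
Write $z=(y,h)$. By Proposition \ref{prop:gauss}(i), the orbit of $z$ is relatively compact and $\theta_th\to0$ in $\Omega$ as $|t|\to\infty$. Limit sets of relatively compact orbits are nonempty, compact, connected and invariant, and $\Theta$ acts as $\phi$ on $M\times\{0\}$. If $a\in\Lambda$, there are arbitrarily remote pieces of the orbit, of length at least $1$, that start and end arbitrarily close to $a$. By \eqref{eq:chain}, $a\in\cR$.
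\end{Dem}

We now show that an orbit which leaves a forward limit set at time $-\infty$ can be imitated in finite time, by a control that vanishes in the past.

\begin{lem}\label{lem:steer}
Let $K$ be a forward limit set on which $\sigma$ is elliptic. Let $(y,h)\in M\times\cH$ satisfy $\dist(\varphi_t(h)y,K)\to0$ as $t\to-\infty$. For every $\eta>0$ there are neighbourhoods $O$ of $K$ and $O'$ of $y$ with the following property. For all $a\in O$ and $y'\in O'$, there are $u>0$ and $k\in\cH_+$ such that
\[
\varphi_u(k)a=y'\qquad\text{and}\qquad\|\theta_uk-h\|\leq\eta .
\]
\end{lem}

\begin{Dem}
Let $a,\tilde a$ be close to each other and to $K$. Let $(c_t)_{t\in[0,1]}$ be the geodesic from $a$ to $\tilde a$, run with a fixed smooth time change that is constant near $0$ and $1$. The curve $\gamma_t=\phi_t(c_t)$ stays in a compact neighbourhood of $K$ on which $\sigma$ has a smooth right inverse $\sigma^{-1}$. It is driven by the control $g$ with $\dot g_t=\sigma^{-1}(\gamma_t)D\phi_t(c_t)\dot c_t$. This derivative is supported in $(0,1)$, and its $C^1$ norm is at most $C\dist(a,\tilde a)$. So $g$ takes $a$ to $\phi_1\tilde a$ in time $1$, and $\|g\|\leq C'\dist(a,\tilde a)$.

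Let $K$ be the forward limit set of $y_*$, and let $a,a'$ lie in a small open neighbourhood $O$ of $K$. The orbit of $y_*$ passes close to $a$ at some time $t_1$, and close to $\phi_{-1}a'$ at some time $t_2>t_1+1$. Steer $a$ to $\phi_{t_1+1}y_*$, follow $\phi$ up to $\phi_{t_2}y_*$, and steer to $a'$. If $O$ is small enough, we get $T'>0$ and $g\in\cD_+$, with $\dot g$ supported in $(0,T')$, such that $\|g\|\leq\eta/2$ and $\varphi_{T'}(g)a=a'$.

Choose $T$ with $\|h^T-h\|\leq\eta/2$ and $\varphi_{-T}(h)y\in O$, and put $O'=\{y':\varphi_{-T}(h)y'\in O\}$. Given $a\in O$ and $y'\in O'$, take $g$ and $T'$ as above for $a'=\varphi_{-T}(h)y'$. Then $u=T'+T$ and $k=g+\theta_{-u}h^T$ have the required properties, by the cocycle identity.
\end{Dem}

\section{Exit from a domain}\label{sec:exit}

Let $D\subset M$ be open, with $\partial D\neq\emptyset$. In this section we assume the following.

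\medskip

\noindent\textbf{(A)} \emph{Every point of $\partial D$ is a limit of points outside $\overline D$. There is a forward limit set $K\subset D$, on which $\sigma$ is elliptic, that contains every complete orbit of $\phi$ lying in $\overline D$. The starting point $x$ satisfies $\phi_tx\in D$ for all $t\geq0$.}

\medskip

The basic case is a regular domain whose closure is attracted to a stable equilibrium or a stable limit cycle $K$. The noise may degenerate away from $K$. Put $\tau=\inf\{t\geq0:X_t\notin D\}$ and, for $y\in\partial D$,
\[
U_D(y)=\inf\big\{I(h):\ \varphi_t(h)y\in\overline D\text{ for all }t\leq0\big\},\qquad\bar U=\inf_{\partial D}U_D .
\]
By Lemma \ref{lem:limit} and (A), the orbits in this definition tend to $K$ as $t\to-\infty$. Note that $h$ is not constrained at positive times. We begin by excluding early exits.

\begin{lem}\label{lem:early}
Let $F\subset\partial D$ be closed and $c<\inf_FU_D$. Then, uniformly in $T\geq1$,
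\[
\P_\eps\big(\tau\leq T,\ X_\tau\in F\big)\leq o(1)+Te^{-c/\eps^2}\qquad\text{as }\eps\to0 .
\]
\end{lem}

\begin{Dem}
Let $C_n$ be the set of $(y,u,\omega)\in F\times[0,1]\times\Omega$ such that $\varphi_{-s}(\theta_u\omega)y\in\overline D$ for all $s\in[0,n]$. These sets are closed and decreasing. Since $c<\inf_FU_D$, their intersection misses the compact set $F\times[0,1]\times\{I\leq c\}$. Hence some $C_n$, with $n\geq1$, misses it. The projection $A$ of this $C_n$ on $\Omega$ is closed and disjoint from $\{I\leq c\}$. So $\inf_AI>c$, and $\P_\eps(A)\leq e^{-c/\eps^2}$ for small $\eps$.

Suppose that $\tau\in[j,j+1]$ for an integer $j\geq n$, and that $X_\tau\in F$. The cocycle identity at the random time $\tau$ gives $\varphi_{-s}(\theta_\tau\omega)X_\tau=X_{\tau-s}\in\overline D$ for $s\in[0,n]$. Thus $\theta_j\omega\in A$. As the shifts preserve $\P_\eps$, the probability in the statement is at most $\P_\eps(\tau\leq n)+T\,\P_\eps(A)$. The first term tends to $0$, because $\P_\eps\to\delta_0$ and $\phi_tx$ stays in $D$.
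\end{Dem}

To force an exit we use times around which the noise is small. The next lemma shows that such times are frequent.

\begin{lem}\label{lem:quiet}
Let $\cN$ be a neighbourhood of $0$ in $\Omega$, let $k_1,\dots,k_r\in\cD_+$ and $\eta>0$. Put $Q=\cN\cap\{\max_i\ell_{k_i}\leq\eta\}$. There are $C,\eps_0>0$ such that, for all $\eps\leq\eps_0$, $n\geq1$ and $L\geq Cn^C$,
\[
\P_\eps\big(\theta_{jL}\omega\notin Q\text{ for all }j=1,\dots,n\big)\leq e^{-n}.
\]
\end{lem}

\begin{Dem}
We may take for $\cN$ a $p$-variation ball on some interval $[-a,a]$. Up to null sets, $Q$ is then measurable with respect to the Gaussian space $\cG$ spanned by the $\ell_{k_i}$ and by the closed span $\cG_0$ of the increments of the first level on $[-a,a]$. By the open mapping theorem, each $g\in\cG$ can be written $g_0+\sum_i\alpha_i\ell_{k_i}$, with $g_0\in\cG_0$ and $\|g_0\|_{L^2}+\eps\sum_i|\alpha_i|\leq C\|g\|_{L^2}$. By scaling, $C$ does not depend on $\eps$.

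We bound the correlations between $\cG$ and its shift by a large time $s$. Those between $\cG_0$ and its shift are $O(s^{2H-2})$, by (G1) in the appendix. The covariance of $\ell_k$ with an increment of the noise is $\eps^2$ times the corresponding increment of $k$, so it vanishes away from the support of $\dot k$. Finally $\langle k_i,\theta_sk_j\rangle=O(s^{-2H})$, because the Fourier transform of $|\xi|^{2H-1}$ is a multiple of $|t|^{-2H}$ away from the origin. So all correlations are at most $Cs^{-\gamma}$, with $\gamma=\min(2H,2-2H)$.

If $L\geq Cn^{1/\gamma}$ with $C$ large, it follows that $\|\sum_{j\leq n}g_j\circ\theta_{jL}\|_{L^2}^2\leq2\sum_{j\leq n}\|g_j\|_{L^2}^2$ for all $g_j\in\cG$. By (G2), the probability in the statement is at most $\P_\eps(Q^c)^{n/2}$. It remains to note that $\P_\eps(Q^c)\leq e^{-2}$ for small $\eps$.
\end{Dem}

\begin{lem}\label{lem:late}
Assume $\bar U<\infty$. For every $\eta>0$ there are $C,\eps_0>0$ such that
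\[
\P_\eps\Big(\tau>Cn^Ce^{(\bar U+2\eta)/\eps^2}\Big)\leq2e^{-n}\qquad\text{for all }n\geq1,\ \eps\leq\eps_0 .
\]
\end{lem}

\begin{Dem}
We first show that for each $a\in\overline D$ there are $k\in\cD_+$ and $t>0$ with
\begin{equation}\label{eq:push}
I(k)<\bar U+\eta\qquad\text{and}\qquad\varphi_t(k)a\notin\overline D .
\end{equation}
If the forward $\phi$-orbit of $a$ leaves $\overline D$, take $k=0$. Otherwise this orbit tends to $K$. Choose $y\in\partial D$ and $h$ as in the definition of $U_D(y)$, with $I(h)<\bar U+\eta$. Apply Lemma \ref{lem:steer} with a small tolerance, and pick $y'\in O'\setminus\overline D$. Wait until the orbit of $a$ enters $O$, then use the control given by that lemma. This yields \eqref{eq:push} with $k\in\cH_+$. Both conditions are open, so we may take $k\in\cD_+$.

By continuity and compactness, we can now find a Borel partition $D_1,\dots,D_r$ of $\overline D$, controls $k_i\in\cD_+$ with $I(k_i)<\bar U+\eta$, times $t_i>0$, and a neighbourhood $\cN$ of $0$, such that
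\[
\varphi_{t_i}(\sT_{k_i}\omega)a\notin\overline D\qquad\text{for all }a\in D_i,\ \omega\in\cN .
\]
Let $T=\max_it_i$, let $Q$ be as in Lemma \ref{lem:quiet}, and put $\kappa=e^{-(\bar U+2\eta)/\eps^2}$.

For $s\geq0$, the event $A_{s,i}=\{\tau>s,\ X_s\in D_i\}$ depends only on the increments of $\omega$ before time $s$. It is therefore invariant under translation by $\theta_{-s}k_i$. By the cocycle identity, this translation maps $A_{s,i}\cap\theta_s^{-1}Q$ into $A_{s,i}\cap\{\tau\leq s+T\}$. Since $\ell_{\theta_{-s}k_i}=\ell_{k_i}\circ\theta_s$, formula \eqref{eq:CM} gives
\begin{equation}\label{eq:hazard}
\P_\eps\big(A_{s,i}\cap\{\tau\leq s+T\}\big)\geq\kappa\,\P_\eps\big(A_{s,i}\cap\theta_s^{-1}Q\big).
\end{equation}

Fix $n$, and let $L=\max(T,Cn^C)$ with $C$ from Lemma \ref{lem:quiet}. Write $q(t)=\P_\eps(\tau>t)$ and $t'=t+(n+1)L$. Sum \eqref{eq:hazard} over $i$ and over $s=t+L,\dots,t+nL$. The events on the left are disjoint subsets of $\{t<\tau\leq t'\}$. By Lemma \ref{lem:quiet}, the events on the right cover $\{\tau>t'\}$ up to a set of probability at most $e^{-n}$. Hence $q(t)-q(t')\geq\kappa\,(q(t')-e^{-n})$, that is,
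\[
q(t')-e^{-n}\leq(1+\kappa)^{-1}\big(q(t)-e^{-n}\big).
\]
Iterate this $\lceil2n/\kappa\rceil$ times from $t=0$. As $1+\kappa\geq e^{\kappa/2}$, we get $q\big(\lceil2n/\kappa\rceil(n+1)L\big)\leq2e^{-n}$.
\end{Dem}

\begin{thm}\label{thm:exit}
Let $H\in(1/4,1)$ and assume \emph{(A)}. As $\eps\to0$,
\[
\eps^2\log\tau\to\bar U\ \text{ in probability},\qquad\eps^2\log\E_\eps[\tau^q]\to q\,\bar U\ \text{ for every }q>0 .
\]
If $F\subset\partial D$ is closed and $\inf_FU_D>\bar U$, then $\P_\eps(X_\tau\in F)\to0$.
\end{thm}

\begin{Dem}
If $\bar U>0$, Lemma \ref{lem:early} with $F=\partial D$ shows that $\P_\eps(\tau\leq e^{c/\eps^2})\to0$ for every $c\in(0,\bar U)$. If $\bar U=0$, we use instead that $\P_\eps(\tau\leq1)\to0$. This gives the lower bounds on $\tau$ and on its moments. If $\bar U<\infty$, Lemma \ref{lem:late} shows that all moments of $\tau e^{-(\bar U+2\eta)/\eps^2}$ are bounded as $\eps\to0$, which gives the upper bounds. For the last claim, choose $\bar U<c'<c<\inf_FU_D$ and $T=e^{c'/\eps^2}$. Then $\P_\eps(\tau>T)\to0$, and $\P_\eps(\tau\leq T,\,X_\tau\in F)\to0$ by Lemma \ref{lem:early}.
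\end{Dem}

\begin{example}
The barrier of a gradient system is no longer a difference of potential. Take additive noise in the plane, $b(y)=(-\gamma_1y_1,-\gamma_2y_2)$ with $\gamma_i>0$, and $D=(-r_1,r_1)\times(-r_2,r_2)$. An orbit that stays in $\overline D$ at negative times ends at $y_i=\int_{-\infty}^0e^{\gamma_it}\,dh^i_t$. The variance of $\int_{-\infty}^0e^{\gamma t}\,dB^i_t$ is $\Gamma(2H+1)/(2\gamma^{2H})$. By the Cauchy--Schwarz inequality,
\[
U_D(y)\geq\frac{\gamma_1^{2H}y_1^2+\gamma_2^{2H}y_2^2}{\Gamma(2H+1)} .
\]
Equality holds at the midpoints of the sides. There the optimal orbit is $\pm r_i$ times a correlation function, so it stays in $\overline D$. For $\gamma=(1,16)$ and $r=(4,1)$, the potential has the same minimum on all four sides. Yet the exit occurs near $(0,\pm1)$ if $H<1/2$, and near $(\pm4,0)$ if $H>1/2$.
\end{example}

\section{Stationary laws and metastability}\label{sec:meta}

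We replace (A) by the following global assumption.

\medskip

\noindent\textbf{(B)} \emph{The field $\sigma$ is elliptic everywhere, and $\cR$ is a disjoint union of finitely many forward limit sets $K_1,\dots,K_N$.}

\medskip

It holds, for elliptic $\sigma$, when $b$ is a gradient with finitely many critical points, a Morse--Smale field, or an Axiom A field without cycles. Put $E_i=K_i\times\{0\}$. By Lemma \ref{lem:limit}, the orbit of each $z\in M\times\cH$ tends to one set $E_{\alpha(z)}$ as $t\to-\infty$, and to one set $E_{\alpha'(z)}$ as $t\to+\infty$. Define
\begin{align*}
V_{ij}&=\inf\{I(h):\ \alpha(y,h)=i\text{ and }\alpha'(y,h)=j\text{ for some }y\},\\
V_j(x)&=\inf\{I(h):\ \alpha'(x,h)=j\},\\
U_i(y)&=\inf\{I(h):\ \alpha(y,h)=i\},\\
U(x,y)&=\inf\{I(h):\ \varphi_t(h)x=y\text{ for some }t\geq0\}.
\end{align*}
By ellipticity, any smooth curve that follows $\phi$ outside a bounded time interval is an orbit of finite action. So all these costs are finite.

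A probability measure on $Z$ is \emph{adapted} if it has the form $\mu_\omega(dy)\,\P_\eps(d\omega)$, where $\mu_\omega$ depends measurably on the increments of $\omega$ at negative times only. Fix $\lambda\in(0,\infty]$ and put $\beta=e^{-\lambda/\eps^2}$. If $\lambda<\infty$, we study the adapted measure
\[
\mu_\eps=\int_0^\infty\beta e^{-\beta t}\,(\Theta_t)_*(\delta_x\otimes\P_\eps)\,dt .
\]
Its marginal on $M$ is the law of $X$ at an independent exponential time of mean $e^{\lambda/\eps^2}$. If $\lambda=\infty$, we let $\mu_\eps$ be \emph{any} adapted $\Theta$-invariant probability measure. Its marginal on $M$ is the law of a non-anticipating stationary solution of \eqref{eq:sde}. Such measures exist because $M$ is compact; see \cite{Cra91} or \cite[Section 1.7]{Arn98}, where they are called Markov measures. In both cases we have, for $s>0$,
\begin{equation}\label{eq:resolvent}
\mu_\eps=e^{-\beta s}(\Theta_s)_*\mu_\eps+\rho_s,\qquad\rho_s=\int_0^s\beta e^{-\beta t}\,(\Theta_t)_*(\delta_x\otimes\P_\eps)\,dt,
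\end{equation}
with $\beta=0$ and $\rho_s=0$ if $\lambda=\infty$. Finally we set
\[
V^\lambda_{ij}=\min\big\{V_{ij},\ \lambda+V_j(x)\big\}\qquad(i\neq j).
\]

\subsection{Subsequential rate functions}

Along any sequence $\eps\to0$, the measures $\P_\eps$ are exponentially tight, since they satisfy an LDP with good rate function on a Polish space \cite[Exercise 4.1.10]{DZ98}. As $M$ is compact, so are the $\mu_\eps$. Along a subsequence they therefore satisfy an LDP with some good rate function $J$ \cite[Lemma 4.1.23]{DZ98}. We fix such a subsequence until Section \ref{sec:main}. By the contraction principle, $J(y,\omega)\geq I(\omega)$.

For $s\in(0,\infty]$, put $\chi_s(y,h)=0$ if $\varphi_{-t}(h)y=x$ for some finite $t\in[0,s]$, and $\chi_s(y,h)=\infty$ otherwise. Let $\lambda$ and $s$ be finite. Then $\rho_s$ is the image, under the continuous map $(t,\omega)\mapsto\Theta_t(x,\omega)$, of a measure comparable to $\beta\,dt\otimes\P_\eps$ on $[0,s]\times\Omega$. So $\rho_s$ satisfies the LDP with good rate function $\lambda+I+\chi_s$. The rate function of a sum is the minimum of the rate functions, and \eqref{eq:resolvent} gives, for every $\lambda\in(0,\infty]$,
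\begin{equation}\label{eq:Jflow}
J(z)=\min\big\{J(\Theta_{-s}z),\ \lambda+I(h)+\chi_s(z)\big\},\qquad z=(y,h)\in M\times\cH .
\end{equation}
In particular $J$ is nonincreasing along orbits, and $J(x,h)\leq\lambda+I(h)$. Adaptedness gives a second identity.

\begin{lem}\label{lem:future}
For $y\in M$, $h\in\cH$ and $k\in\cH_+$, we have $J(y,h+k)-I(h+k)=J(y,h)-I(h)$.
\end{lem}

\begin{Dem}
It suffices to prove that
\begin{equation}\label{eq:future}
J(y,h+k)\leq J(y,h)+\langle h,k\rangle+I(k)
\end{equation}
whenever $J(y,h)<\infty$, since we can then exchange $h$ and $h+k$. By lower semicontinuity of $J$, we may assume $k\in\cD_+$. Then $\sT_k$ does not change the increments at negative times. As $\mu_\eps$ is adapted, \eqref{eq:CM} holds with $\mu_\eps$ in place of $\P_\eps$, for Borel subsets of $Z$.

Let $\eta>0$. Choose $k'\in\cH$ with $\|k-k'\|\leq\eta$ such that $\ell_{k'}$ is a finite linear combination of coordinates of the first level of $\omega$. Then $\ell_{k'}$ is continuous on $\Omega$, and $\ell_{k'}(h)=\langle h,k'\rangle$. With $r=\eta\sqrt{2(J(y,h)+1)}$, we have $\P_\eps(\ell_{k-k'}>r)\leq e^{-(J(y,h)+1)/\eps^2}$. Let $O$ be an open neighbourhood of $(y,h)$ on which $\ell_{k'}\leq\langle h,k'\rangle+\eta$. Then
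\[
\mu_\eps(\sT_kO)\geq\exp\Big(-\frac{\langle h,k'\rangle+\eta+r+I(k)}{\eps^2}\Big)\Big(\mu_\eps(O)-e^{-(J(y,h)+1)/\eps^2}\Big).
\]
Since $\mu_\eps(O)$ has rate at most $J(y,h)$, the infimum of $J$ on the closure of $\sT_kO$ is at most $J(y,h)+\langle h,k'\rangle+\eta+r+I(k)$. Shrinking $O$ and then letting $\eta\to0$ gives \eqref{eq:future}.
\end{Dem}

These two identities determine $J$ up to $N$ constants.

\begin{prop}\label{prop:form}
The function $J$ has a finite constant value $w_i$ on each $E_i$, and $\min_iw_i=0$. For $z=(y,h)\in M\times\cH$,
\begin{equation}\label{eq:past}
\lim_{s\to\infty}J(\Theta_{-s}z)=w_{\alpha(z)}+I(h),
\end{equation}
and
\begin{equation}\label{eq:form}
J(z)=I(h)+\min\big\{w_{\alpha(z)},\ \lambda+\chi_\infty(z)\big\}.
\end{equation}
\end{prop}

\begin{Dem}
Let $i=\alpha(z)$ and $a\in K_i$. Lemma \ref{lem:steer} provides $u_n>0$ and $k_n\in\cH_+$ such that $\Theta_{u_n}(a,k_n)=(y,\theta_{u_n}k_n)$ and $\|\theta_{u_n}k_n-h\|\to0$. By monotonicity along orbits and Lemma \ref{lem:future},
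\[
J(y,\theta_{u_n}k_n)\leq J(a,k_n)=J(a,0)+I(k_n).
\]
Lower semicontinuity gives $J(z)\leq J(a,0)+I(h)$. Taking $z\in E_i$ shows that $J$ has a constant value $w_i\in[0,\infty]$ on $E_i$. Applying the inequality to $\Theta_{-s}z$ gives $J(\Theta_{-s}z)\leq w_i+I(h)$.

For the converse, put $y_s=\varphi_{-s}(h)y$. Since $\theta_{-s}h^s\in\cH_+$, Lemma \ref{lem:future} gives
\[
J(\Theta_{-s}z)=J\big(y_s,\theta_{-s}(h-h^s)\big)+I(h)-I(h-h^s).
\]
As $s\to\infty$, we have $\|h-h^s\|\to0$ and $\dist(y_s,K_i)\to0$. So the lower limit of the right side is at least $w_i+I(h)$. This proves \eqref{eq:past}, and \eqref{eq:form} follows by letting $s\to\infty$ in \eqref{eq:Jflow}.

Monotonicity and lower semicontinuity give $w_{\alpha'(z)}\leq J(z)$ for all $z\in M\times\cH$. Since $J$ vanishes somewhere, $\min_iw_i=0$. The same inequality gives $w_j\leq w_i+V_{ij}$, so all the $w_j$ are finite.
\end{Dem}

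\subsection{Balance equations}

Let $S$ be a nonempty proper subset of $\{1,\dots,N\}$. Put
\[
c(S)=\min_{i\in S,\ j\notin S}\big(w_i+V^\lambda_{ij}\big),\qquad m(S)=\min_{i\in S}w_i,\qquad E_S=\bigcup_{i\in S}E_i .
\]
Let $O_S^\delta$ be the open $\delta$-neighbourhood of $E_S$ in $Z$, and $\overline O{}_S^\delta$ its closure. Fix $\delta_0>0$ such that $2\delta_0<\dist(K_i,K_j)$ for all $i\neq j$.

\begin{lem}\label{lem:cross}
Let $c<c(S)$. For all small $\delta>0$, the following holds.
\begin{itemize}
\item[(i)] If $z\in\overline O{}^\delta_S$ and $J(z)\leq c$, then $\Theta_tz\notin\overline O{}^\delta_{S^c}$ for all $t\geq0$.
\item[(ii)] If $m(S)+\lambda+I(h)\leq c$, then $\Theta_t(x,h)\notin\overline O{}^\delta_{S^c}$ for all $t\geq0$.
\end{itemize}
\end{lem}

\begin{Dem}
Suppose that (i) fails. Then there are $z_n=(y_n,h_n)$ with $J(z_n)\leq c$, times $t_n\geq0$, and an index $i_0\in S$, such that
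\begin{equation}\label{eq:situation}
\dist(z_n,E_{i_0})\to0\qquad\text{and}\qquad\dist(\Theta_{t_n}z_n,E_{S^c})\to0 .
\end{equation}
The forward orbits of the $z_n$ lie in the compact set $\{J\leq c\}$. Let $s^1_n\leq t_n$ be the first time at which the orbit of $z_n$ is at distance $\delta_0$ from $E_{i_0}$. As $E_{i_0}$ is compact and invariant, $s_n^1\to\infty$. Along a subsequence, $\Theta_{s_n^1}z_n$ converges to a point $z^1=(y^1,h^1)$ at distance $\delta_0$ from $E_{i_0}$.

The whole orbit of $z^1$ lies in $\{J\leq c\}$, and its negative half stays within distance $\delta_0$ of $E_{i_0}$. So $\alpha(z^1)=i_0$, and $w_{i_0}+I(h^1)\leq c$ by \eqref{eq:past}. Since $c<c(S)$, the index $i_1=\alpha'(z^1)$ belongs to $S$. The orbit of $z^1$ does not meet the invariant set $E_{S^c}$, so $t_n-s_n^1\to\infty$. We can therefore choose $u_n\leq t_n-s_n^1$, tending to infinity slowly enough, such that $\dist(\Theta_{s^1_n+u_n}z_n,E_{i_1})\to0$. We are back in the situation \eqref{eq:situation}, with $i_1$ in place of $i_0$.

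Repeating the argument along nested subsequences, we get indices $i_l\in S$ and limits $z^l=(y^l,h^l)$ of $\Theta_{s_n^l}z_n$, for all $l\geq1$, such that
\[
s_n^{l+1}-s_n^l\to\infty,\qquad\alpha(z^l)=i_{l-1},\qquad\alpha'(z^l)=i_l,\qquad\dist(z^l,E_{i_{l-1}})=\delta_0 .
\]
The vectors $\theta_{-s_n^l}h^l$ are asymptotically orthogonal as $n\to\infty$. Also $\langle h_n,\theta_{-s_n^l}h^l\rangle\to\|h^l\|^2$, by Proposition \ref{prop:gauss}(i). Hence, for every $l_0$,
\[
0\leq\Big\|h_n-\sum_{l\leq l_0}\theta_{-s_n^l}h^l\Big\|^2=\|h_n\|^2-\sum_{l\leq l_0}\|h^l\|^2+o(1).
\]
It follows that $\sum_l\|h^l\|^2\leq2c$, so $\|h^l\|\to0$.

Let $\delta>0$. For large $l$, all shifts of $h^l$ lie in $\cN_\delta$. By \eqref{eq:chain}, there are $2\delta$-chains from a point of $K_{i_{l-1}}$ to $y^l$, and from $y^l$ to a point of $K_{i_l}$. Any two points of one $K_i$ are joined by such a chain as well. So a $2\delta$-chain joins $y^l$ to $y^{l'}$ for all large $l<l'$. Consequently every accumulation point of $(y^l)$ belongs to $\cR$. But such a point is at distance exactly $\delta_0$ from one of the $K_i$, so it belongs to none of them. This contradiction proves (i).

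Suppose that (ii) fails. Then there are $h_n$ with $m(S)+\lambda+I(h_n)\leq c$, and times $t_n\geq0$, such that $\dist(\Theta_{t_n}(x,h_n),E_{S^c})\to0$. We may assume that $h_n\to h$ in $\Omega$. Since $c<c(S)$, we have $I(h)<V_j(x)$ for every $j\notin S$. So the orbit of $(x,h)$ tends to $E_S$ and never meets $E_{S^c}$, which forces $t_n\to\infty$. Take $\delta$ as in (i), and $t$ such that $\Theta_t(x,h)\in O_S^\delta$. For large $n$, the point $\Theta_t(x,h_n)$ lies in $O^\delta_S$, and $J\leq\lambda+I(h_n)\leq c$ there. Its orbit later enters $O^\delta_{S^c}$, contradicting (i).
\end{Dem}

\begin{prop}\label{prop:balance}
For every nonempty proper subset $S$, we have $c(S)=c(S^c)$.
\end{prop}

\begin{Dem}
Let $\eta>0$, $c=c(S)-\eta$ and $m=m(S)$. Take $\delta<\delta_0$ as in Lemma \ref{lem:cross}, and so small that $\overline O{}^\delta_S$ misses the compact set $\{J\leq m-\eta\}$. We drop $\delta$ from the notation. Let $A$ be the set of $z\in Z$ such that the sequence $(\Theta_kz)_{k=0,1,\dots}$ enters $O_S\cup O_{S^c}$, and does so first in $O_S$. Then $O_S\subset A$ and $O_{S^c}\subset A^c$. For an integer $n\geq1$, we have $\rho_n(Z)=1-e^{-\beta n}$, and \eqref{eq:resolvent} can be rearranged as
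\begin{equation}\label{eq:flux}
e^{-\beta n}\mu_\eps\big(A\setminus\Theta_n^{-1}A\big)+\mu_\eps(A)\,\rho_n(A^c)=e^{-\beta n}\mu_\eps\big(\Theta_n^{-1}A\setminus A\big)+\mu_\eps(A^c)\,\rho_n(A).
\end{equation}

\emph{The left side has rate at least $c-\eta$.} Let $G$ be the closed set of $z$ such that $\Theta_kz\notin O_S\cup O_{S^c}$ for $k=0,\dots,L$. Every orbit of finite action eventually stays in $O_S\cup O_{S^c}$. By compactness, we can choose $L$ so that $G$ misses $M\times\{I\leq c(S)\}$, and hence also $\{J\leq c(S)\}$. We have
\[
A\setminus\Theta_n^{-1}A\ \subset\ G\cup\Theta_n^{-1}G\cup\bigcup_{0\leq k\leq k'\leq n+L}\big(\Theta_k^{-1}\overline O_S\cap\Theta_{k'}^{-1}\overline O_{S^c}\big).
\]
This closed set misses $\{J\leq c\}$, by Lemma \ref{lem:cross}(i) and monotonicity of $J$. So the first term has rate at least $c$. The second term is present only if $\lambda<\infty$. For it we use
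\[
A\subset G\cup\bigcup_{k\leq L}\Theta_k^{-1}\overline O_S,\qquad A^c\subset G\cup\bigcup_{k\leq L}\Theta_k^{-1}\overline O_{S^c}.
\]
The first of these closed sets misses $\{J\leq m-\eta\}$, so $\mu_\eps(A)$ has rate at least $m-\eta$. By Lemma \ref{lem:cross}(ii), the second contains no point $\Theta_t(x,h)$ with $t\geq0$ and $\lambda+I(h)\leq c-m$. So $\rho_n(A^c)$ has rate at least $c-m$, and the product has rate at least $c-\eta$.

\emph{For large $n$, the right side has rate at most $c(S^c)+\eta$.} Let $i\notin S$ and $j\in S$. Choose $z=(y,h)$ with $\alpha(z)=i$, $\alpha'(z)=j$ and $I(h)\leq V_{ij}+\eta$. After a time shift, $z\in O_{S^c}$, and $\Theta_nz\in O_S$ for all large $n$. The open set $O_{S^c}\cap\Theta_n^{-1}O_S$ then contains $z$ and lies in $\Theta_n^{-1}A\setminus A$. By \eqref{eq:form}, the first term has rate at most $w_i+V_{ij}+\eta$.

If $\lambda<\infty$, choose $h$ with $\alpha'(x,h)=j$ and $I(h)\leq V_j(x)+\eta$. For large $n$ we have $\Theta_n(x,h)\in O_S$, so $\rho_n(O_S)$ has rate at most $\lambda+V_j(x)+\eta$. Moreover $\mu_\eps(O_{S^c})$ has rate at most $w_i$. So the second term has rate at most $w_i+\lambda+V_j(x)+\eta$. Minimising over $i$ and $j$ proves the claim.

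Comparing the two sides of \eqref{eq:flux} gives $c(S)-2\eta\leq c(S^c)+\eta$. Let $\eta\to0$, then exchange $S$ and $S^c$.
\end{Dem}

\subsection{The large deviation principle}\label{sec:main}

An \emph{$i$-tree} is a spanning tree on $\{1,\dots,N\}$ with all its edges oriented towards $i$. Put
\[
W_i^\lambda=\min_{i\text{-trees }\mathfrak t}\ \sum_{(j\to k)\in\mathfrak t}V^\lambda_{jk},\qquad w_i^\lambda=W_i^\lambda-\min_jW_j^\lambda .
\]
For $\lambda=\infty$ these numbers do not depend on $x$.

\begin{thm}\label{thm:meta}
Let $H\in(1/4,1)$ and $\lambda\in(0,\infty]$, and assume \emph{(B)}. The measures $\mu_\eps$ satisfy the LDP on $Z$, with the good rate function equal to
\[
I(h)+\min\big\{w^\lambda_{\alpha(y,h)},\ \lambda+\chi_\infty(y,h)\big\}
\]
on $M\times\cH$ and to $\infty$ elsewhere. Their marginals on $M$ satisfy the LDP with good rate function
\[
R^\lambda(y)=\min\Big\{\min_i\big(w_i^\lambda+U_i(y)\big),\ \lambda+U(x,y)\Big\}.
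\]
In particular, every family of non-anticipating stationary solutions of \eqref{eq:sde} satisfies the LDP with rate function $R^\infty=\min_i(w_i^\infty+U_i)$.
\end{thm}

\begin{Dem}
We show that $w_i=w_i^\lambda$ for every subsequence as above. This is clear if $N=1$. Otherwise, consider the Markov chain on $\{1,\dots,N\}$ with transition probabilities $N^{-1}e^{-V_{ij}^\lambda/\eps^2}$ for $i\neq j$. By the tree formula \cite[Chapter 6, Lemma 3.1]{FW12}, its stationary weight at $i$ is proportional to the sum, over $i$-trees, of the products of the transition probabilities along the edges. This weight therefore has rate $w_i^\lambda$. The stationary fluxes across a cut are equal in both directions. So $c^\lambda(S)=c^\lambda(S^c)$ for all $S$, where $c^\lambda$ is defined like $c$, with $w^\lambda$ in place of $w$.

Let $v=\min_i(w_i-w_i^\lambda)$, and let $S$ be the set of indices at which this minimum is attained. If $S$ is a proper subset, then $c(S)=c^\lambda(S)+v$, whereas $c(S^c)>c^\lambda(S^c)+v$. This contradicts Proposition \ref{prop:balance}. So $w-w^\lambda$ is constant, and it vanishes because both vectors have minimum $0$.

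By Proposition \ref{prop:form}, every sequence $\eps\to0$ thus has a subsequence along which the LDP holds with the stated rate function. Hence it holds for the whole family. The statement on the marginals follows from the contraction principle.
\end{Dem}

\begin{cor}\label{cor:meta}
Assume \emph{(B)}, and suppose that $w_i^\lambda=0$ for a single index $i$. Let $O$ be a neighbourhood of $K_i$. If $\lambda<\infty$, the fraction of the time interval $[0,e^{\lambda/\eps^2}]$ that $X$ spends in $O$ tends to $1$ in probability. If $\lambda=\infty$, the stationary mass of $O$ tends to $1$.
\end{cor}

\begin{Dem}
If the rate function of Theorem \ref{thm:meta} vanishes at $z=(y,h)$, then $h=0$ and $\alpha(z)=i$. Since $w^\lambda_{\alpha'(z)}\leq J(z)=0$, also $\alpha'(z)=i$. So the $\phi$-orbit of $y$ tends to $K_i$ in both directions. It is therefore a connected subset of $\cR$, and $y\in K_i$. Hence $\mu_\eps(O^c\times\Omega)\to0$. For $\lambda<\infty$, the expected fraction of $[0,1/\beta]$ spent outside $O$ is at most $e\,\mu_\eps(O^c\times\Omega)$.
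\end{Dem}

\appendix

\section{Gaussian facts}

\begin{Dem}[ of Proposition \ref{prop:gauss}]
(i) On a compact interval, the laws of the lifts of $\eps B$ satisfy the LDP in $p$-variation topology. The good rate function is half the squared Cameron--Martin norm on Young lifts of Cameron--Martin paths, and is infinite elsewhere; see \cite{MS06} and \cite[Theorem 15.55]{FV10}. The norm on an interval is the least norm of an extension in $\cH$. Since $\Omega$ is the projective limit of the spaces over $[-n,n]$, the Dawson--G\"artner theorem \cite[Theorem 4.6.1]{DZ98} gives the LDP on $\Omega$. A ball of $\cH$ is then compact in $\Omega$. Projection on the first level is continuous and injective on it, hence a homeomorphism onto the ball with the topology of locally uniform convergence. On a ball, this is the weak topology.

(ii) Multiplication by the indicator of a half-line is bounded on the homogeneous Sobolev space of order $s$ when $|s|<1/2$ \cite[Lemma 1(i)]{NS09}. By translation invariance, the maps $h\mapsto h^T$ are bounded on $\cH$, uniformly in $T$. So it suffices to treat the dense set of $h$ with $\dot h\in C_c^\infty$. For these, $h^T=h$ when $T$ is large. Moreover $\theta_{-T}h^T$ is approximated by elements of $\cD_+$, by translating it to the right and mollifying.

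(iii) The translation operator is constructed in \cite[Section 9.4]{FV10}. Almost surely, the lift of $\eps B+k$ is the translate of the lift of $\eps B$ \cite[Lemma 15.58]{FV10}. Formula \eqref{eq:CM} is then the Cameron--Martin theorem.
\end{Dem}

The two results below are used in Lemma \ref{lem:quiet}.

\medskip

\noindent\textbf{(G1)} (Norros and Saksman \cite{NS09}.) Fix $a>0$. The largest correlation between an element of the closed span of the increments of $B$ on $[-a,a]$, and an element of the corresponding span on $[s-a,s+a]$, is $O(s^{2H-2})$ as $s\to\infty$.

\medskip

\noindent\textbf{(G2)} (Chen, Dafnis and Paouris \cite[Theorem 1]{CDP15}.) Let $\cG_1,\dots,\cG_n$ be subspaces of a centred Gaussian space such that $\|\sum_jg_j\|_{L^2}^2\leq2\sum_j\|g_j\|_{L^2}^2$ for all $g_j\in\cG_j$. If each $f_j$ is nonnegative, bounded and $\sigma(\cG_j)$-measurable, then $\E\prod_jf_j\leq\prod_j\|f_j\|_{L^2}$. The cited theorem is stated for finite-dimensional $\cG_j$. The separable case follows by conditioning each $f_j$ on increasing finite-dimensional subspaces of $\cG_j$.

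\end{document}
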